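\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm2}{Theorem}
\newtheorem*{cor2}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\La}{\Lambda}
\newcommand{\Kt}{\widetilde{K}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
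\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\ot}{\otimes}
\newcommand{\ps}[1]{[[#1]]}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\numberwithin{equation}{section}

\begin{document}
\title{Greenberg's generalized conjecture and capitulation of even $K$-groups for almost all cyclic extensions of degree $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\footnotesize
\noindent Greenberg conjectured that the inverse limit of the $p$-class groups in the compositum of all $\Zp$-extensions of a number field is pseudo-null. For every prime $p$ and every imaginary abelian field $F$, we prove this conjecture for $100\%$ of the cyclic extensions of $F$ of degree $p$, ordered by discriminant. For the same fields, the $p$-parts of the class groups and of all higher even $K$-groups capitulate in the compositum.
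\end{abstract}

\section{Introduction}

Let $p$ be a prime and let $K$ be a number field. We write $\Kt$ for the compositum of all $\Zp$-extensions of $K$, and put $\La_K=\Zp\ps{\Gal(\Kt/K)}$. As $L$ runs over the finite extensions of $K$ in $\Kt$, the $p$-class groups $A_L$ form an inverse system under the norm maps. Its limit $X_{\Kt}$ is a finitely generated torsion $\La_K$-module. Greenberg's generalized conjecture \cite[Conjecture 3.5]{G01} asserts that $X_{\Kt}$ is \emph{pseudo-null}, that is, its support has codimension at least two. By a theorem of Lai and Tan \cite[Corollary 1.2.1]{LT}, this is equivalent to $\varinjlim_L A_L=0$. Lim \cite{Lim} established the corresponding equivalence for even $K$-groups: when $K$ is totally imaginary or $p$ is odd, and $i\geq 2$,
\begin{equation}\label{Lim}
\varprojlim_L K_{2i-2}(\Op_L)[p^\infty]\ \text{ is pseudo-null}\quad\Longleftrightarrow\quad \varinjlim_L K_{2i-2}(\Op_L)[p^\infty]=0.
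\end{equation}

These equivalences leave open whether the limits do vanish. Minardi \cite{Mi} proved the conjecture for imaginary quadratic fields of class number prime to $p$. There are further results on fields with small class groups or small cyclotomic Iwasawa modules, due among others to Itoh \cite{It}, Fujii \cite{Fu17, Fu21}, Takahashi \cite{Ta}, Assim and Boughadi \cite{AB}, and Yanagisawa \cite{Ya}. Marshall \cite{Ma} gave a going-up theorem for subfields of $\Kt$. Bandini \cite{Ba} and Nguyen Quang Do \cite{NQD} gave criteria in terms of smaller multiple $\Zp$-extensions. Following McCallum \cite{Mc} and McCallum--Sharifi \cite{MS}, Sharifi \cite{Sh} verified the conjecture for $\Q(\mu_p)$ with $p<1000$, and Lim deduced that the even $K$-groups capitulate for these fields. To our knowledge, the conjecture was not known to hold with density one in any family of all extensions of a number field with a given Galois group.

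In this paper we prove such a result. We say that a property holds for \emph{almost all} cyclic extensions $K/F$ of degree $p$ if it holds for a proportion tending to $1$ of those whose relative discriminant has norm at most $X$, as $X\to\infty$.

\begin{thm2}[Theorem \ref{main}]
Let $p$ be any prime and let $F$ be an imaginary abelian field. Then almost all cyclic extensions $K/F$ of degree $p$ satisfy Greenberg's generalized conjecture. Moreover, for almost all $K$ one has
\[ \varinjlim_{L\subseteq\Kt} A_L=0\qquad\text{and}\qquad \varinjlim_{L\subseteq\Kt} K_{2i-2}(\Op_L)[p^\infty]=0\quad\text{for every } i\geq 2.\]
\end{thm2}

We do not assume the conjecture for $F$ itself. The theorem holds more generally for every $F$ that contains a CM field and for which the cyclotomic $\mu$-invariant of $F(\mu_p)$ vanishes. The modules involved are large: the number of generators of $X_{\Kt}$ tends to infinity in probability (Proposition \ref{large}).

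We now outline the proof. Fix a suitable $\Zp^2$-extension $F_\infty/F$. Call a character $\theta:G_F\to\Fp$ \emph{good} if the second Iwasawa cohomology group of $F_\infty/F$, twisted by $\theta$, is pseudo-null. Suppose that $K$ is cut out by $\chi$. Some first layer of a $\Zp$-extension of $K$ comes from a character $\psi$ of $G_F$ which is not a multiple of $\chi$. It suffices to show that the $p$ characters $\psi+a\chi$ are good (Proposition \ref{reduction}). The trivial character is not among them, which is why nothing is required of $F$. The proof then rests on two assertions.
\begin{enumerate}
\item[(I)] Bad characters are rare. Modulo $\zeta_p-1$ the twisted module is not pseudo-null in general, and we work at the generic points of its support, whose residue fields are local fields of characteristic $p$. There, a bad character forces a cup product matrix to lie on a fixed hypersurface. This matrix is a sum of contributions from the ramified primes, each governed by a Frobenius element in an infinite Heisenberg extension (Section \ref{cup}).
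\item[(II)] The character $\psi$, over which we have no direct control, rarely belongs to a prescribed rare set (Proposition \ref{sieve}).
\end{enumerate}
The use of cup products to prove pseudo-nullity goes back to \cite{MS, Sh}, and their interpretation as first-order terms is developed in \cite{LLSWW}. The characters $\psi$ lie in the kernel of a R\'edei matrix, and (II) is a first-moment bound in the spirit of \cite{FK}. Expansion in powers of $\zeta_p-1$ is also the starting point of Smith's work \cite{Sm}, although we use none of his results.

For $p=2$ the base field can be allowed to vary.

\begin{cor2}[Corollary \ref{quartic}]
Let $p=2$. The conclusions of the theorem hold for $100\%$ of the quartic fields that contain an imaginary quadratic field, ordered by discriminant.
\end{cor2}

\section{Perturbations of two-term complexes}\label{algebra}

In this section $A$ is a Noetherian local domain of dimension two with residue field $\kappa$, and $\pi$ is a nonzero element of its maximal ideal. A bar denotes reduction to $\kappa$. Our first lemma is a statement of Bertini type. The point is that the polynomial involves only the reduction of the perturbation.

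\begin{lemma}\label{bertini}
Let $E,E'$ be free $A$-modules of ranks $n,n'$. Let $\Phi:E\to E'$ and $D:A^m\to E'$ be linear maps, where $D$ is split injective after inverting $\pi$, and suppose that $n'<m+n$. Then there is a nonzero polynomial $P$ on $\Hom_\kappa(\bar E,\coker\bar\Phi)$ with the following property. If $\Theta:E\to E'$ is linear and
\[(D,\Phi+\pi\Theta):A^m\oplus E\to E'\]
fails to be surjective at some prime $\fh$ not containing $\pi$, then $P$ vanishes at the class of $\bar\Theta$.
\end{lemma}

\begin{proof}
We may assume that $n'>m$. Consider the projective space over $A$ of lines $[y:w]$ in $E'^*\oplus E^*$. Over $A[1/\pi]$, the equations
\[yD=0,\qquad y\Phi+\pi w=0\]
define a projective bundle of relative dimension $n'-m-1$. Its closure $Y$ is an integral scheme of dimension at most $n'-m+1$. Hence the closed fibre $Y_0$ has dimension at most $n'-m<n$. On $Y_0$ we have $y\bar\Phi=0$, so $y$ is a linear form on $\coker\bar\Phi$.

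For a point of $Y_0$ with $y\neq0$, the equation $yB=w$ imposes $n$ independent conditions on $B\in\Hom(\bar E,\coker\bar\Phi)$. So the maps $B$ satisfying one of these equations lie in a proper closed subset. Let $P\ne0$ vanish on it.

If surjectivity fails at $\fh$, there is a form $y\neq0$ over the residue field of $\fh$ with $yD=0$ and $y(\Phi+\pi\Theta)=0$. Then $[y:y\Theta]$ is a point of $Y$. As $Y$ is proper over $A$, this point specializes to a point of $Y_0$ satisfying $w=y\bar\Theta$, and there necessarily $y\neq 0$.
\end{proof}

\begin{lemma}\label{perturb}
Let $C$ be a graded $A$-module without $\pi$-torsion, with two differentials $d$ and $d'=d+\pi b$. Assume that each cohomology group of $(C,d')$ is finitely generated. Let $\Phi_0:E^1\to E^2$ be a complex of finite free modules in degrees $1,2$ with $\bar\Phi_0=0$, and let $(j^1,j^2)$ be a quasi-isomorphism from it to $(C,d)$. Then there are maps $\Theta_0:E^1\to E^2$ and $k^a:E^a\to C^a$ such that $(j^1+\pi k^1,j^2+\pi k^2)$ is a quasi-isomorphism from the complex $\Phi_0+\pi\Theta_0:E^1\to E^2$ to $(C,d')$, and
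\begin{equation}\label{firstorder}
\bar b\,\bar j^1=\bar j^2\bar\Theta_0-\bar d\,\bar k^1.
\end{equation}
\end{lemma}

\begin{proof}
The two differentials agree modulo $\pi$, so $H^3(C,d')=0$ by Nakayama's lemma. Since $\pi bj^2=d'j^2$, the map $bj^2$ takes values in $d'$-cocycles. Thus $bj^2=-d'k^2$ for some $k^2$. Then $j'=j^2+\pi k^2$ takes values in $d'$-cocycles, and its image generates $H^2(C,d')$ by Nakayama's lemma. Next,
\[d'j^1-j'\Phi_0=\pi(bj^1-k^2\Phi_0),\]
so we may write $bj^1-k^2\Phi_0=j'\Theta_0-d'k^1$. This gives (\ref{firstorder}) and shows that $(j^1+\pi k^1,j')$ is a map of complexes. It is a quasi-isomorphism modulo $\pi$, and hence a quasi-isomorphism.
\end{proof}

We also need a standard estimate for small values of polynomials.

\begin{lemma}\label{small}
Let $\kappa$ be a local field of characteristic $p$, let $s\in\kappa$ satisfy $0<|s|<1$, and fix $M,e\geq1$. There are $c,C>0$ such that the following holds. For every $\varepsilon>0$ and every polynomial $P$ over $\kappa$ in $M$ variables, of degree at most $e$ and with a coefficient of absolute value at least $1$, the set $\{w\in\Fp\ps{s}^M:|P(w)|\leq\varepsilon\}$ has Haar measure at most $C\varepsilon^c$.
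\end{lemma}

\begin{proof}
Let $M=1$ and $\varepsilon<1$. Factoring $P$ over $\bar\kappa$ shows that the set is covered by $e$ balls of radius $\varepsilon^{1/e}$. In general, view $P$ as a polynomial in $w_1$, and choose a coefficient $P_j(w_2,\dots,w_M)$ which itself has a coefficient of absolute value at least $1$. Apply induction to the set where $|P_j|\leq\varepsilon^{1/2}$, and the one-variable case to its complement.
\end{proof}

\section{Arithmetic}\label{arithmetic}

From now on $F$ is a number field containing a CM field, and $F'=F(\mu_p)$. We assume that the $\mu$-invariant of the cyclotomic $\Zp$-extension of $F'$ is zero. By Ferrero and Washington \cite{FW}, every imaginary abelian field satisfies these hypotheses. Put $r=[F:\Q]/2\geq 1$.

Let $S$ be the set of places above $p$ and $\infty$. For a finite set $\Sigma\supseteq S$, write $G_\Sigma=G_\Sigma(F)$ for the Galois group of the maximal extension of $F$ unramified outside $\Sigma$. We set
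\[H^2_{\Iw}(\Kt/K,\Zp(i))=\varprojlim_{L\subseteq\Kt}H^2(G_S(L),\Zp(i)).\]

\begin{theorem}\label{main}
For almost all cyclic extensions $K/F$ of degree $p$, the following statements hold.
\begin{enumerate}
\item[(a)] The $\La_K$-module $H^2_{\Iw}(\Kt/K,\Zp(i))$ is pseudo-null for every $i\in\Z$.
\item[(b)] The module $X_{\Kt}$ is pseudo-null, and $\varinjlim_{L\subseteq\Kt}A_L=0$.
\item[(c)] $\varinjlim_{L\subseteq\Kt}K_{2i-2}(\Op_L)[p^\infty]=0$ for every $i\geq2$.
\end{enumerate}
\end{theorem}

The proof will be completed in Section \ref{counting}. In this section we reduce it to a statement about characters of $G_F$. Fix a decomposition group $G_v$ at each place $v$. For $q\notin S$, fix elements $\sigma_q,\tau_q\in G_q$ lifting Frobenius and a generator of tame inertia.

\begin{lemma}\label{Finfty}
There is a $\Zp^2$-extension $F_\infty/F$ which contains the cyclotomic $\Zp$-extension and in which every prime above $p$ has an open decomposition group.
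\end{lemma}

\begin{proof}
The assertion is preserved by finite base change, so we may assume that $F$ is a CM field. We need $\ell\in\Hom(G_F,\Qp)$ whose restriction to $G_v$ is not a multiple of the cyclotomic homomorphism $\ell_{\cyc}$, for every $v\mid p$. A $\Qp$-vector space is not a finite union of proper subspaces, so it suffices to treat one $v$.

For each $a\in F\ot\Qp$ with $\bar a=-a$, class field theory provides a homomorphism $\ell_a$ which equals $\Tr(a\log(\cdot))$ on $(\Op_F\ot\Zp)^\times$. If $v=\bar v$ and $a_v\ne0$, then $\ell_a$ is nonzero on the local units of the form $u/\bar u$, on which $\ell_{\cyc}$ vanishes.

If $v\neq\bar v$, let $\alpha$ generate a positive power of $v$, and normalize $\log p=0$. By reciprocity, the value of $\ell_a$ at $p\in F_v^\times$ is a nonzero rational multiple of $\Tr(a\log\alpha)$. No nonzero power of $\alpha/\bar\alpha$ is a power of $p$, so $\log\alpha\neq\log\bar\alpha$. We may therefore choose $a$ so that this value is nonzero, whereas $\ell_{\cyc}$ vanishes at $p\in F_v^\times$.
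\end{proof}

Fix such an $F_\infty$, a primitive $p$-th root of unity $\zeta$, and an integer $i$. Put
\[G=\Gal(F_\infty/F),\quad \Op=\Zp[\zeta],\quad\pi=\zeta-1,\quad\La=\Op\ps{G},\quad R=\La/\pi=\Fp\ps{G}.\]
Let $\cC=\Hom(G_F,\Fp)$, and let $\cQ$ be the set of primes $q\notin S$ which split completely in $F'$. For $\theta\in\cC$, the set $Q(\theta)$ of primes outside $S$ at which $\theta$ ramifies lies in $\cQ$. Write $\N(\theta)=\prod_{q\in Q(\theta)}\N q$.

Let $T_\theta$ be the $i$-th Tate twist of the module $\La$ on which $g\in G_F$ acts by $\zeta^{\theta(g)}(g|_{F_\infty})^{-1}$. The module $\bar T=T_\theta/\pi$ does not depend on $\theta$. Define
\[H(\theta)=H^2(G_{S\cup Q(\theta)},T_\theta),\qquad \bar H=H^2(G_S,\bar T).\]
We call $\theta$ \emph{good} if $H(\theta)$ is pseudo-null over $\La$, and \emph{bad} otherwise.

We use the following standard facts (see \cite[Chapters 3--5]{Ne} and \cite[Chapter VIII]{NSW}). Let $T$ be a finite free module over a complete Noetherian local ring with finite residue field of characteristic $p$, with a continuous action of $G_\Sigma$. Its continuous cochains form a complex of flat modules, compatible with tensoring by finitely generated modules. The cohomology is finitely generated and vanishes above degree $2$, so $H^2$ commutes with base change. The Euler characteristic is $-r\operatorname{rank}T$. Finally, for a finite set $Q$ disjoint from $\Sigma$ there is an exact sequence
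\begin{multline}\label{gysin}
0\to H^1(G_\Sigma,T)\to H^1(G_{\Sigma\cup Q},T)\to\bigoplus_{q\in Q}T(-1)^{\sigma_q=1}\\
\to H^2(G_\Sigma,T)\to H^2(G_{\Sigma\cup Q},T)\to\bigoplus_{q\in Q}H^2(F_q,T)\to0,
\end{multline}
in which $H^2(F_q,T)=T(-1)/(\sigma_q-1)$.

\begin{lemma}\label{torsion}
The $R$-module $H^2(G_\Sigma,\bar T)$ is torsion for every finite $\Sigma\supseteq S$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the cyclotomic quotient of $G$. The hypothesis on $\mu$ says that the second Iwasawa cohomology of $\Zp(1)$ over the cyclotomic $\Zp$-extension of $F'$ is finitely generated over $\Zp$. Over $F'$ the Tate twist is trivial modulo $p$, and corestriction to $F$ is surjective. Hence $\bar H\ot_R\Fp\ps{\Gamma}$ is finite, and $\bar H$ is torsion. No $\sigma_q$ is trivial in $G$, so the general case follows from (\ref{gysin}).
\end{proof}

\begin{defn}
A character $\theta\in\cC$ is \emph{attached} to a nonzero $\chi\in\cC$ if $\theta\notin\Fp\chi$, $Q(\theta)\subseteq Q(\chi)$, and $\theta|_{G_q}$ is a multiple of $\chi|_{G_q}$ for every $q\in Q(\chi)$.
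\end{defn}

If $\theta$ is attached to $\chi$, then so is $\theta+a\chi$ for every $a\in\Fp$.

\begin{proposition}\label{reduction}
Let $K/F$ be cut out by $\chi\neq0$. If every character attached to $\chi$ is good, then $H^2_{\Iw}(\Kt/K,\Zp(i))$ is pseudo-null.
\end{proposition}

\begin{proof}
Put $\Sigma=S\cup Q(\chi)$, and let $\Op(\chi)$ be $\Op$ with the action $\zeta^\chi$. The module $H^1(G_\Sigma,\Op(\chi))$ has rank at least $r\geq1$. It also contains the nonzero torsion class $g\mapsto(\zeta^{\chi(g)}-1)/\pi$, which reduces to $\chi$. Its reduction modulo $\pi$ is therefore a subspace of $H^1(G_\Sigma,\Fp)$ of dimension at least two. Choose a class $\Psi$ whose reduction $\psi$ is not in $\Fp\chi$. For $q\in Q(\chi)$, the group $H^1(F_q,\Op(\chi))$ is killed by $\pi$, so it is generated by the torsion class above. Thus $\psi$ is attached to $\chi$.

The restriction of $\Psi$ to $G_K$ is a homomorphism to the torsion-free group $\Op$. So $\psi|_{G_K}$ factors through $\Gal(\Kt/K)$, and $g\mapsto\zeta^{-\psi(g)}g|_{F_\infty}$ defines a local homomorphism $f:\La_K\to\La$. By base change,
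\[M:=H^2(G_S(K),T_\psi)\cong H^2_{\Iw}(\Kt/K,\Zp(i))\ot_{\La_K,f}\La.\]
If the Iwasawa cohomology group is not pseudo-null, its support contains $V(h)$ for a non-unit $h\in\La_K$. Then $\Supp M$ contains $V(f(h))$, and $M$ is not pseudo-null. It therefore suffices to show that $M$ is pseudo-null.

Put $T=T_\psi\ot\Zp[\Gal(K/F)]$. By (\ref{gysin}) for $K$ and Shapiro's lemma, $M$ is the kernel of
\[H^2(G_\Sigma,T)\to\bigoplus_{q\in Q(\chi)}H^2(F_q,T).\]
The module $T/\pi$ is a successive extension of copies of $\bar T$. So $(\pi)\notin\Supp M$ by Lemma \ref{torsion}. After inverting $\pi$, the module $T$ is the direct sum of the $T_{\psi+a\chi}$. Another application of (\ref{gysin}) embeds $M[1/\pi]$ in $\bigoplus_aH(\psi+a\chi)[1/\pi]$. Each $\psi+a\chi$ is good, so $M$ is pseudo-null.
\end{proof}

We now sort the bad characters. Let $\fp$ be a height one prime of $R$, and let $\mathfrak P$ be its preimage in $\La$. Put $A=\La_{\mathfrak P}$. This is a regular local ring of dimension two, and its residue field $\kappa$ is a local field of characteristic $p$. Let $\eta:G_F\to\kappa^\times$ send $g$ to the image of $(g|_{F_\infty})^{-1}$. It is a nontrivial character with values in the torsion-free group of $1$-units. We put
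\[V=\bar T\ot_R\kappa=\kappa(\eta)(i),\qquad V^*=\kappa(\eta^{-1})(1-i).\]

For $q\in\cQ$, write the image of $\sigma_q$ in $G$ as $\gamma^{p^e}$ with $\gamma\notin G^p$, and set $\fp_q=(\gamma-1)R$. Then $\eta(\sigma_q)=1$ if and only if $\fp=\fp_q$. If $q\in\cQ$ and $\fp_q\neq\fp$, all the groups $H^j(F_q,V)$ vanish. If $v\mid p$, then $H^2(F_v,V)=0$ by Lemma \ref{Finfty} and local duality.

\begin{defn}
A character $\theta$ is \emph{bad at} $\fp$ if $\Supp H(\theta)$ contains a prime $\fh\subseteq\mathfrak P$ with $\pi\notin\fh$. For a finite set $Q_0\subseteq\{q\in\cQ:\fp_q=\fp\}$, let $\cB(\fp,Q_0)$ be the set of $\theta$ that are bad at $\fp$ and satisfy $\{q\in Q(\theta):\fp_q=\fp\}=Q_0$.

A prime $q\in\cQ$ is \emph{exceptional} if, for $\fp=\fp_q$, every class in $H^1(G_S,V)$ restricts to zero on $G_q$.
\end{defn}

By Lemma \ref{torsion}, $(\pi)\notin\Supp H(\theta)$. So if $\theta$ is bad, the support contains a height one prime $\fh\ne(\pi)$. Taking $\mathfrak P$ minimal over $(\fh,\pi)$, we see that \emph{every bad character lies in some} $\cB(\fp,Q_0)$.

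\section{Cup products in characteristic $p$}\label{cup}

Throughout this section we fix $\fp$ and $Q_0$, and put $\Sigma=S\cup Q_0$ and $\cG=G_\Sigma(F')$. We identify $\mu_p$ with $\Fp$ by means of $\zeta$.

Choose cocycles representing bases of $H^1(G_\Sigma,V)$ and $H^1(G_\Sigma,V^*)$, and collect them into vector-valued cocycles $\bx$ and $\by$. Then $\bx\cup\by$ takes values in $\cM(1)$, where
\[\cM=\Hom_\kappa\big(H^1(G_\Sigma,V),H^1(G_\Sigma,V^*)^*\big)\]
is a space of matrices. Since $H^2(G_\Sigma,\cM(1))=H^2(G_\Sigma,\mu_p)\ot\cM$, there is a finite subgroup $\cM_0\subseteq\cM$ such that
\begin{equation}\label{phi}
\bx\cup\by=d\varphi+c_0,
\end{equation}
with $\varphi$ a continuous cochain and $c_0$ a cocycle with values in $\cM_0(1)$. For $g\in\cG$ with $\eta(g)\neq1$, define
\[\Xi(g)=\varphi(g)-\frac{\bx(g)\ot\by(g)}{\eta(g)-1}\in\cM.\]

For $q\in\cQ$ and $\theta\in\cC$, define $t_q(\theta)\in\Fp$ by the rule $\inv_q(\theta\cup\xi)=t_q(\theta)\xi(\sigma_q)$ for unramified $\xi\in H^1(F_q,\mu_p)$. The number $t_q(\theta)$ is linear in $\theta$. It determines, and is determined by, the restriction of $\theta$ to the inertia group at $q$. The main result of the section is the following.

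\begin{proposition}\label{hypersurface}
\begin{enumerate}
\item[(a)] Suppose that $\fp\notin\Supp\bar H$, and that $Q_0$ is empty or consists of one non-exceptional prime. Then $\cB(\fp,Q_0)$ is empty.
\item[(b)] In general there is a nonzero polynomial $P$ on $\cM$, invariant under translation by $\cM_0$, which vanishes at
\[b(\theta):=\sum_{q\in Q(\theta)\setminus Q_0}t_q(\theta)\,\Xi(\sigma_q)\]
for every $\theta\in\cB(\fp,Q_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Divide $\cB(\fp,Q_0)$ into finitely many classes according to the restrictions of its members to the groups $G_v$, $v\in\Sigma$. Fix a class and a member $\theta_1$ of it. Let $\theta$ be any member of the class, and put
\[\delta=\theta-\theta_1,\qquad\Sigma'=S\cup Q(\theta_1)\cup Q(\theta).\]
Thus $\delta|_{G_v}=0$ for $v\in\Sigma$. By (\ref{gysin}), adding primes $q\in\cQ$ with $\fp_q\ne\fp$ changes neither the cohomology of $V$ and $V^*$, nor that of $T_\theta$ and $T_{\theta_1}$ after tensoring with $A$.

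\medskip\noindent\emph{Step 1: a presentation.}
Put $m=|Q_0|$ and $n=\dim H^1(G_\Sigma,V)$. Since $H^0(G_\Sigma,V)=0$, we have $\dim H^2(G_\Sigma,V)=n-r$. The kernel $Z$ of
\[H^2(G_\Sigma,V)\to\bigoplus_{q\in Q_0}H^2(F_q,V)\]
has dimension $n-r-m$. Fix a minimal free complex $\Phi_0:E^1\to E^2$ over $A$, with a quasi-isomorphism $(j^1,j^2)$ to $C^\bullet(G_{S\cup Q(\theta_1)},T_{\theta_1})\ot A$. Then $\bar E^a=H^a(G_\Sigma,V)$. Fix also a projection $\pr:E^2\to E^2_0$ onto a direct summand lifting $Z$.

The complexes $C^\bullet(G_{\Sigma'},T_{\theta_1})\ot A$ and $C^\bullet(G_{\Sigma'},T_\theta)\ot A$ have the same underlying graded module. Their differentials differ by $\pi b$, where $\bar b$ is the cup product with $\delta$. Let $\Theta_0$ and $k^1$ be given by Lemma \ref{perturb}. For a $1$-cochain $f$, put $\ev(f)=(f(\sigma_q),f(\tau_q))_{q\in Q_0}$. Define $E'=E^2_0\oplus A^{2m}$, and maps $E^1\to E'$ by
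\[\Phi=(\pr\circ\Phi_0,\ \ev\circ j^1),\qquad\Theta=(\pr\circ\Theta_0,\ \ev\circ k^1).\]
Let $D:A^m\to A^{2m}\subseteq E'$ send $(a_q)$ to $((\sigma_q-1)a_q,(\tau_q-1)a_q)_q$, for the action on $T_\theta$. Each $\tau_q-1$ acts by a unit times $\pi$, so $D$ is split injective over $A[1/\pi]$. The maps $\Phi$ and $D$ depend only on $\theta_1$, and $E'$ has rank $m+n-r$.

Let $\fh$ witness that $\theta$ is bad at $\fp$. Over the residue field of $\fh$, the map $\Phi_0+\pi\Theta_0$ is not surjective, so its kernel has dimension at least $r+1$. For $\xi$ in this kernel, $(j^1+\pi k^1)\xi$ is a cocycle. Its restriction to $G_q$, $q\in Q_0$, is a coboundary, because $H^1(F_q,T_\theta/\fh)$ is killed by a power of $\pi$. Hence $(\Phi+\pi\Theta)\xi$ lies in the image of $D$. It follows that $(D,\Phi+\pi\Theta)$ has a kernel of dimension at least $r+1$ at $\fh$, and so is not surjective there.

By Lemma \ref{bertini}, a nonzero polynomial $P_1$, independent of $\theta$, vanishes at the class of $\bar\Theta$ in $\Hom(\bar E^1,U)$, where
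\[U=\coker\bar\Phi=Z\oplus\big(\kappa^{2m}/\ev(H^1(G_\Sigma,V))\big).\]

Under the hypotheses of (a) we have $H^2(G_S,V)=0$. Then (\ref{gysin}) shows that $Z=0$ and, if $Q_0=\{q\}$, that some class in $H^1(G_\Sigma,V)$ is ramified at $q$. As $q$ is not exceptional, there is also an unramified class that is nonzero at $\sigma_q$. So $U=0$ and $P_1$ is a nonzero constant. This proves (a).

\medskip\noindent\emph{Step 2: duality.}
The group $H^2_c(G_{\Sigma'},V)$ consists of the pairs $(c,(w_v)_{v\in\Sigma'})$, where $c$ is a $2$-cocycle and $dw_v=c|_{G_v}$, modulo the pairs $(df,(f|_{G_v}+da_v)_v)$. By Poitou--Tate duality \cite[\S5.4]{Ne}, it is dual to $H^1(G_{\Sigma'},V^*)=H^1(G_\Sigma,V^*)$. The pairing with a cocycle $y$ is
\begin{equation}\label{PT}
\sum_{v\in\Sigma'}\inv_v(w_v\cup y-\epsilon|_{G_v}),\qquad\text{where } d\epsilon=c\cup y.
\end{equation}
Given $(c,(w_v))$, write $c=\bar j^2[c]-df$ and set
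\[\rho(c,(w_v))=\big([c],\ \ev(w+f)\big)\in U,\]
where $\ev$ is applied to $w_q+f$ at $q\in Q_0$. This is well defined, because $G_q$ acts trivially on $V$ for $q\in Q_0$. It is surjective, because the classes in $Z$ are locally trivial everywhere and each $w_q$ can be changed by an arbitrary homomorphism $G_q\to V$.

One enlarges $\Sigma'$ by taking $w_q$ unramified at the new primes, and this respects both $\rho$ and (\ref{PT}). So $\rho$ is a surjection $H^1(G_\Sigma,V^*)^*\to U$ which does not depend on $\theta$.

Let $x$ be a cocycle of $G_{\Sigma'}$ with values in $V$. For $q\in\Sigma'\setminus\Sigma$ write $x|_{G_q}=dv_q$. Consider the pair with
\[c=\delta\cup x,\qquad w_v=0\quad(v\in\Sigma),\qquad w_q=-\delta\cup v_q\quad(q\in\Sigma'\setminus\Sigma).\]
Its class depends only on the class of $x$, so we obtain an element $B\in\cM$. Taking $x=\bar j^1\xi$ and using (\ref{firstorder}), we find that $\rho\circ B$ is the class of $\bar\Theta$. Thus $B$ is a zero of the nonzero polynomial $P_2=P_1(\rho\circ\,\cdot\,)$ on $\cM$.

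\medskip\noindent\emph{Step 3: computation of $B$.}
We apply (\ref{PT}) to $\bx$ and $\by$. By (\ref{phi}), we may take $\epsilon=-\delta\cup\varphi+\epsilon_0$, where $\epsilon_0$ has values in $\cM_0(1)$ and $d\epsilon_0=\delta\cup c_0$. Work modulo $\cM_0$. The places of $\Sigma$ contribute nothing, since $\delta$ vanishes there.

At $q\in\Sigma'\setminus\Sigma$ we have $\mathbf v_q=\bx(\sigma_q)/(\eta(\sigma_q)-1)$, and the contribution is
\[\inv_q\big(\delta\cup(\varphi-\mathbf v_q\cup\by)\big).\]
Modulo $\cM_0$, the cochain $\varphi-\mathbf v_q\cup\by$ is an unramified cocycle of $G_q$, with value $\Xi(\sigma_q)$ at $\sigma_q$. The contribution is therefore $t_q(\delta)\Xi(\sigma_q)$, and
\[B\equiv b(\theta)-b(\theta_1)\pmod{\cM_0}.\]
We take for $P$ the product of the polynomials $P_2(\,\cdot-b(\theta_1)+m_0)$, over all $m_0\in\cM_0$ and all the classes.
\end{proof}

It remains to see that $\Xi$ is spread out. Let $\Omega\subseteq\cG$ be the set on which $|\eta(g)-1|$ attains its maximum. It is nonempty, open, closed and stable under conjugation.

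\begin{lemma}\label{spread}
Fix $e\geq1$. There are $c>0$ and $C>1$ with the following property. Let $P$ be a nonzero $\cM_0$-invariant polynomial on $\cM$ of degree at most $e$, and let $\nu\geq1$ be an integer. Then $\{g\in\Omega:P(\Xi(g))=0\}$ is contained in a conjugation-invariant subset of $\cG$ which has Haar measure at most $Cp^{-c\nu}$ and is a union of cosets of an open normal subgroup of index at most $C^\nu$.
\end{lemma}

\begin{proof}
We regard $\varphi$ and $\Xi$ as having values in $\cM/\cM_0$. For $g,h\in\cG$ we have
\begin{equation}\label{law}
\begin{gathered}
\bx(gh)=\bx(g)+\eta(g)\bx(h),\qquad\by(gh)=\by(g)+\eta(g)^{-1}\by(h),\\
\varphi(gh)=\varphi(g)+\varphi(h)-\eta(g)^{-1}\bx(g)\ot\by(h).
\end{gathered}
\end{equation}

First, $\Xi$ is a class function. Replacing $(\bx,\varphi)$ by $(\bx-d\mathbf v,\varphi-\mathbf v\cup\by)$ preserves $\Xi$ and (\ref{law}), so we may assume that $\bx(g)=0$. For $g'=hgh^{-1}$, applying (\ref{law}) to $g'h=hg$ gives
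\[\bx(g')=(1-\eta(g))\bx(h),\qquad\varphi(g')=\varphi(g)-\bx(h)\ot\by(g').\]
Hence $\Xi(g')=\varphi(g)=\Xi(g)$.

Next, let $\cK=\cG\cap\ker\eta$, and let $W\subseteq\cM$ be the closed subgroup generated by the elements
\[\langle h,h'\rangle=\bx(h)\ot\by(h')-\bx(h')\ot\by(h),\qquad h,h'\in\cK.\]
By (\ref{law}), right multiplication by a suitable commutator of $h$ and $h'$ preserves $\Omega$ and translates $\Xi$ by $\langle h,h'\rangle$. So the image under $\Xi$ of the Haar measure on $\Omega$ is invariant under $W$.

We claim that $W$ spans $\cM$ over $\kappa$. The group $G_\Sigma/\cK$ is abelian and acts nontrivially on $V$ and $V^*$, so restriction to $\cK$ is injective on $H^1$ for both modules. Fix $g\in\Omega$. Conjugation by $g$ multiplies $\bx|_{\cK}$ by $\eta(g)$ and $\by|_{\cK}$ by $\eta(g)^{-1}\neq\eta(g)$. The coordinates $x_a,y_b$ of $\bx$ and $\by$ are therefore linearly independent functions on $\cK$. Suppose that a linear form with coefficients $\lambda_{ab}$ kills every $\langle h,h'\rangle$. Comparing the coefficients of $x_a(h)$ gives $\sum_b\lambda_{ab}y_b(h')=0$ for all $h'$, so $\lambda_{ab}=0$. This proves the claim.

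Moreover,
\[\langle ghg^{-1},h'\rangle+\langle g^{-1}hg,h'\rangle=(\eta(g)+\eta(g)^{-1})\langle h,h'\rangle.\]
So $W$ is stable under $s=\eta(g)+\eta(g)^{-1}-2$, which satisfies $0<|s|<1$. Thus $W$ contains $\bigoplus_k\Fp\ps{s}e_k$ for some $\kappa$-basis $(e_k)$ of $\cM$.

Normalize $P$ so that its largest coefficient has absolute value $1$. Since $\Xi(\Omega)$ is compact, each polynomial $w\mapsto P(\Xi(g)+\sum w_ke_k)$ has a coefficient bounded away from zero, uniformly in $P$ and $g\in\Omega$. By Lemma \ref{small} and the invariance under $W$, the conjugation-invariant set
\[\{g\in\Omega:|P(\Xi(g))|\leq p^{-\nu}\}\]
has measure $O(p^{-c\nu})$. Membership in this set depends only on $(\eta,\bx,\by,\varphi)$ modulo the $O(\nu)$-th power of a uniformizer. By (\ref{law}), these reductions define a quotient group of $\cG$ of order at most $C^\nu$.
\end{proof}

\section{Counting characters}\label{counting}

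Implied constants may depend on $F$, $p$, $i$ and on fixed auxiliary data, but not on $X$. Put
\[\beta=\frac{p-1}{[F':F]}\geq1,\qquad z=1-\frac1p,\qquad\text{so that}\qquad\sum_{q\in\cQ,\ \N q\leq X}\frac{p-1}{\N q}=\beta\log\log X+O(1).\]
By Wright \cite{Wr} (see also \cite[Theorem 3.1]{Wo}),
\[\cN(X):=\#\{\chi\in\cC:\N(\chi)\leq X\}\asymp X(\log X)^{\beta-1}.\]
The relative discriminant of the field cut out by $\chi$ has norm $\asymp\N(\chi)^{p-1}$. We may therefore measure sets of density zero by $\N(\chi)$.

We call an element of $\bigoplus_{q\in\cQ}\Fp$ a \emph{datum}, and define its norm to be the product of the norms of the primes in its support. By (\ref{gysin}), the map $\chi\mapsto t(\chi)=(t_q(\chi))_q$ has finite kernel and cokernel. So there are $O(X(\log2X)^{\beta-1})$ data of norm at most $X$. Consequently, uniformly in finite sets $Q\subseteq\cQ$,
\begin{equation}\label{divisible}
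\#\{\chi:\N(\chi)\leq X,\ Q(\chi)\supseteq Q\}\ll\cN(X)\prod_{q\in Q}\frac{p-1}{\N q}.
\end{equation}

We shall use the following upper bound form of the Chebotarev theorem. Let $L/F'$ be a finite Galois extension and let $\mathcal Z\subseteq\Gal(L/F')$ be stable under conjugation. The number of unramified primes of $F'$ of norm at most $X$ with Frobenius in $\mathcal Z$ is
\begin{equation}\label{BT}
\ll\frac{|\mathcal Z|}{[L:F']}\cdot\frac X{\log X}
\end{equation}
for large $X$, in each of the following cases.
\begin{enumerate}
\item[(i)] $L/F'$ is unramified outside a fixed finite set and has degree at most $(\log X)^{1/2}$. This follows from \cite[Theorem 1.4]{LMO}, since $\log|d_L|\ll[L:F']\log(2[L:F'])$ by \cite[Proposition 6]{Se}.
\item[(ii)] $L/F'$ is abelian and its characters have conductors of norm at most $X^{1/200}$. This follows from \cite[Theorem 1.1]{TZ}.
\end{enumerate}

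\begin{lemma}\label{sparse}
For some $c>0$, each of the following sets has $O(X/(\log X)^{1+c})$ members of norm at most $X$:
\begin{enumerate}
\item[(a)] the set of $q\in\cQ$ with $\fp_q=\fp$, uniformly in $\fp$;
\item[(b)] the set of exceptional primes.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\fp=(\gamma-1)$, the primes in (a) split completely in the $\Zp$-extension fixed by $\gamma$. Apply (\ref{BT}) to the compositum of $F'$ with a layer of degree $\asymp(\log X)^{1/2}$.

For (b), let $x_1,\dots,x_l$ be cocycles generating $H^1(G_S,\bar T)$, which has rank $r\geq1$. The image of $G_S(F'F_\infty)$ under $x_a$ is an ideal $I_a$ of $R$. For every height one prime $\fp$, the nonzero space $H^1(G_S,\bar T)\ot\kappa$ embeds in $H^1(G_S,V)$, on which restriction to $G_S(F'F_\infty)$ is injective. Hence $\sum_aI_a\not\subseteq\fp$. So $\sum_aI_a$ contains a power $\mathfrak m^{\nu_0}$ of the maximal ideal of $R$.

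For $q\in\cQ$ put $J=\fp_q+\mathfrak m^\nu$, so that $R/J\cong\Fp[T]/T^\nu$. The ideal $J$ depends only on $\gamma$ modulo $G^{p^j}$ when $p^j\geq\nu$, so $O(\nu^2)$ ideals occur. For each of them, the cocycles $x_a$ and the action on $\bar T/J$ define a homomorphism
\[G_S(F')\to(R/J)^l\rtimes(R/J)^\times.\]
Its image has order between $p^{\nu-\nu_0}$ and $p^{(l+1)\nu}$. If $q$ is exceptional, then $\sigma_q$ lies in the kernel of the homomorphism belonging to $J=\fp_q+\mathfrak m^\nu$. Take $\nu$ maximal with $p^{(l+1)\nu}\leq(\log X)^{1/2}$. Then (\ref{BT}) bounds the number of exceptional primes by $O(\nu^2p^{-\nu}X/\log X)$.
\end{proof}

\begin{defn}
A set $\cB\subseteq\cC$ is \emph{thin} if, for some $c>0$,
\[\sum_{\theta\in\cB,\ \N(\theta)\leq X}\frac{z^{|Q(\theta)|}}{\N(\theta)}\ll(\log X)^{z\beta-c}.\]
\end{defn}

The next two propositions are the precise forms of assertions (I) and (II) of the introduction.

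\begin{proposition}\label{thin}
Each set $\cB(\fp,Q_0)$ is thin.
\end{proposition}

\begin{proof}
Give a datum with support $Q$ the weight $\prod_{q\in Q}z/\N q$. The data supported on primes of norm at most $X$ have total weight $\asymp(\log X)^{z\beta}$. Let $\mathcal P$ be the set of $q\in\cQ$ with $\exp(\sqrt{\log X})<\N q\leq X$ and $\sigma_q\in\Omega$. Since $\sum_{q\in\mathcal P}1/\N q\gg\log\log X$, the data whose support avoids $\mathcal P$ have total weight $O((\log X)^{z\beta-c})$.

Let $P$ be as in Proposition \ref{hypersurface}(b), and note that $b(\theta)$ depends only on $t(\theta)$. Suppose that $\theta\in\cB(\fp,Q_0)$ is ramified at some $q\in\mathcal P$. Then $t(\theta)$ is obtained from a datum $t'$ by inserting an entry $a\ne0$ at $q$, and
\[P\big(b(t')+a\,\Xi(\sigma_q)\big)=0.\]
Fix $t'$ and $a$. The polynomial $P(b(t')+a\,\cdot\,)$ is nonzero and $\cM_0$-invariant, and has the same degree as $P$. Apply Lemma \ref{spread} with $\nu=\lfloor\log\log Y/(2\log C)\rfloor$, followed by (\ref{BT}). This shows that $O(Y/(\log Y)^{1+c'})$ primes of norm at most $Y$ are possible for $q$, uniformly in $t'$ and $a$. The sum of $1/\N q$ over the possible $q\in\mathcal P$ is thus $O((\log X)^{-c'/2})$. Summing over $t'$ and $a$ completes the proof.
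\end{proof}

\begin{proposition}\label{sieve}
Let $\cB$ be thin. Then the set of $\chi$ to which some member of $\cB$ is attached has density zero.
\end{proposition}

The proof requires one more lemma.

\begin{lemma}\label{regular}
Fix $0<u<1$ and put $Y=\exp((\log X)^u)$. Every nonzero $\theta\in\cC$ with $\N(\theta)\leq X$ satisfies
\begin{equation}\label{split}
\sum_{\substack{q\in\cQ,\ \N q\leq X\\ \theta|_{G_q}=0}}\frac{p-1}{\N q}\leq\Big(\frac\beta p+\beta u\Big)\log\log X+O(1),
\end{equation}
apart from a set of characters with $\sum1/\N(\theta)\ll Y^{-1/3}$.
\end{lemma}

\begin{proof}
The restrictions to $G_{F'}$ of $\zeta^{j\theta}$, $1\leq j<p$, are nontrivial Hecke characters. By orthogonality, it suffices to show for each such character $\lambda$ that
\[\operatorname{Re}\sum_{\N\fQ\leq X}\frac{\lambda(\fQ)}{\N\fQ}\leq u\log\log X+O(1),\]
where $\fQ$ runs over the primes of $F'$. The left side is $\log|L(1+1/\log X,\lambda)|+O(1)$. So the standard bound $L(\sigma,\lambda)\ll\log(2\N(\theta))$ for $\sigma\geq1$ settles the case $\N(\theta)\leq Y$.

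Now consider the characters with $M/2<\N(\theta)\leq M$, where $Y<M\leq2X$. The primes of norm at most $Y$ contribute at most $u\log\log X+O(1)$. Let $\mathcal D(\lambda)$ be the sum over the remaining primes. It is enough to show that $|\mathcal D(\lambda)|\geq1$ for only $M^{o(1)}$ of these characters.

For distinct $\lambda,\lambda'$ in this range, the convexity bound gives
\[\sum_\fn\lambda(\fn)\overline{\lambda'(\fn)}e^{-\N\fn/N}\ll N^{1/2}M^{O(1)}.\]
By duality, there is a constant $C$ such that
\[\sum_\lambda\Big|\sum_{\N\fn\leq N}a_\fn\lambda(\fn)\Big|^2\ll N\sum_\fn|a_\fn|^2\qquad\text{for }N\geq M^C.\]
Put $k=\lceil C\log M/\log Y\rceil$. The Dirichlet polynomial $\mathcal D^k$ is supported on $M^C<\N\fn\leq X^k$, and its coefficients are at most $k!/\N\fn$. Splitting it into dyadic ranges and applying the Cauchy--Schwarz inequality, we obtain
\[\sum_\lambda|\mathcal D(\lambda)|^{2k}\ll(k\log X)^2(k!)^2=M^{o(1)},\]
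since $k\log k+\log\log X\ll(\log X)^{-u}\log M\log\log X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sieve}]
Put $Y_v=\exp((\log X)^{1-v})$ for $0<v\leq1$. Let $n_v(\chi)$ be the number of primes in $Q(\chi)$ of norm greater than $Y_v$. By (\ref{divisible}), the sum of $2^{n_v(\chi)}$ over $\N(\chi)\leq X$ is $O(\cN(X)(\log X)^{\beta v})$. After discarding $o(\cN(X))$ characters, we may therefore assume that
\begin{equation}\label{few}
\sqrt X<\N(\chi)\leq X\qquad\text{and}\qquad n_v(\chi)\leq2\beta v\log\log X
\end{equation}
for $v=1$ and for the finitely many other values of $v$ used below.

\medskip\noindent\emph{A general bound.}
Let $0<u<1/2$. Let $\mathcal T$ be a set of pairs $(\theta,t')$, where $\theta\neq0$, $\N(\theta)\le X$, and $t'$ is a datum with support $Q(\theta)$. Consider the $\chi$ satisfying (\ref{few}) for which there is a pair $(\theta,t')\in\mathcal T$ such that
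\begin{itemize}
\item $\theta$ is attached to $\chi$, and $t(\chi)$ agrees with $t'$ on $Q(\theta)$;
\item $Q(\chi)\setminus Q(\theta)$ contains a prime $q_1$ with $\N q_1>Y_u$.
\end{itemize}
We claim that the number of such $\chi$ is
\begin{equation}\label{general}
\ll X(\log X)^{\beta/p-1+C_1u}\sum_{(\theta,t')\in\mathcal T}\frac{p^{-|Q(\theta)|}}{\N(\theta)}+o(\cN(X)),
\end{equation}
where $C_1=1+\beta+4\beta\log p$.

Choose a finite set $S_0\supseteq S$ such that the $S_0$-class group of $F$ is trivial. For $q\notin S_0$, let $\alpha_q$ generate $q$ in the ring of $S_0$-integers. Fix the pair $(\theta,t')$, the restrictions of $\chi$ at the places of $S_0$, and the part $t''$ of $t(\chi)$ outside $Q(\theta)\cup\{q_1\}$. As $\theta$ is attached to $\chi$, the datum $t''$ is supported on primes $q$ with $\theta|_{G_q}=0$. Also, $\chi|_{G_q}$ is a known multiple of $\theta|_{G_q}$ for each $q\in Q(\theta)$.

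Let $Q'$ be the set of $q\in Q(\theta)\setminus S_0$ with $\N q\leq Y_{2u}$. By (\ref{few}),
\[|Q(\theta)|-4\beta u\log\log X-O(1)\leq|Q'|\ll\log\log X.\]
For $q\in Q'$, every term of the reciprocity law $\sum_v\chi_v(\alpha_q)=0$ is now determined, except the term at $q_1$. On the units at $q_1$, the character $\chi$ is a nonzero multiple of the $p$-th power residue symbol at a prime $\fQ$ of $F'$ above $q_1$. Once this multiple is fixed, the Frobenius of $\fQ$ in $F'(\alpha_q^{1/p}:q\in Q')$ is determined.

This abelian extension of $F'$ has degree $p^{|Q'|}$, and its characters have conductors of norm $Y_{2u}^{O(\log\log X)}=Y_u^{o(1)}$. By case (ii) of (\ref{BT}), the number of possibilities for $q_1$, and hence for $\chi$, is
\[\ll\frac{p^{-|Q'|}X}{\N(\theta)\N(t'')\log Y_u}.\]
If $\theta$ satisfies (\ref{split}), the sum of $1/\N(t'')$ is $O((\log X)^{\beta/p+\beta u})$, which gives the main term of (\ref{general}). For the other $\theta$ this sum is $O((\log X)^\beta)$. By Lemma \ref{regular}, their total contribution is $o(\cN(X))$. This proves the claim.

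\medskip\noindent\emph{Conclusion.}
Let $c$ be as in the definition of thinness. Choose $0<u'<u<1/2$ with $C_1u<c/2$ and $C_1u'<\beta u/(2p)$. Suppose that $\theta\in\cB$ is attached to $\chi$.

First suppose that $Q(\chi)\setminus Q(\theta)$ contains a prime of norm greater than $Y_u$. We apply (\ref{general}) to all pairs with $\theta\in\cB$. There are $(p-1)^{|Q(\theta)|}$ choices of $t'$, so the sum over $\mathcal T$ is $O((\log X)^{z\beta-c})$. Since $\beta/p+z\beta=\beta$, the number of such $\chi$ is $o(\cN(X))$.

Otherwise, $\theta$ is ramified at every prime of $Q(\chi)$ of norm greater than $Y_u$. By (\ref{few}), $Q(\chi)$ contains a prime $q_1$ of norm greater than $Y_{u'}$. Choose $a\in\Fp^\times$ such that $\theta'=\theta-a\chi$ is unramified at $q_1$. For each $a$ we apply (\ref{general}), with $u'$ in place of $u$, to the resulting pairs $(\theta',t')$. These satisfy $t_q(\theta')+at'_q\neq0$ for every $q\in Q(\theta')$ of norm greater than $Y_u$. The sum over $\mathcal T$ is therefore
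\[\ll\prod_{\substack{q\in\cQ\\ \N q\leq Y_u}}\Big(1+\frac{(p-1)^2}{p\,\N q}\Big)\prod_{\substack{q\in\cQ\\ Y_u<\N q\leq X}}\Big(1+\frac{(p-1)(p-2)}{p\,\N q}\Big)\ll(\log X)^{z\beta-\beta u/p}.\]
Again the number of $\chi$ is $o(\cN(X))$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
The $2(p-1)$-th power of the cyclotomic character factors through $\Gal(\Kt/K)$. So changing $i$ by $2(p-1)$ only twists the module in (a) by an automorphism of $\La_K$. It therefore suffices to prove (a) for one $i$ at a time.

Let $Y$ be large. Call $\chi$ \emph{typical} if every $q\in Q(\chi)$ with $\N q>Y$ satisfies the following three conditions: $q$ is not exceptional, $\fp_q\notin\Supp\bar H$, and $\fp_q\neq\fp_{q'}$ for all other $q'\in Q(\chi)$.

By Lemma \ref{torsion}, $\Supp\bar H$ contains only finitely many height one primes. Lemma \ref{sparse} then shows that $\sum1/\N q$ converges over the primes violating one of the first two conditions. It also gives
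\[\sum_{\substack{q,q'\in\cQ\\ \fp_q=\fp_{q'},\ \N q\leq\N q'}}\frac1{\N q\,\N q'}\ll\sum_q\frac1{\N q(\log\N q)^c}<\infty.\]
By (\ref{divisible}), the upper density of the characters that are not typical tends to $0$ as $Y\to\infty$.

Suppose that $\chi$ is typical and that a bad character $\theta$ is attached to it. Then $\theta\in\cB(\fp,Q_0)$ for some $\fp$ and some $Q_0\subseteq Q(\chi)$. By Proposition \ref{hypersurface}(a), $Q_0$ contains no prime of norm greater than $Y$, and $\fp\in\Supp\bar H$ if $Q_0$ is empty. A nonempty $Q_0$ determines $\fp$. So only finitely many pairs $(\fp,Q_0)$ occur for a given $Y$. By Propositions \ref{thin} and \ref{sieve}, these $\chi$ have density zero. Letting $Y\to\infty$, we see that for almost all $\chi$ every attached character is good. Proposition \ref{reduction} now gives (a).

Let $X'_{\Kt}$ be the inverse limit of the $p$-parts of the $S$-class groups. By Kummer theory it embeds in $H^2_{\Iw}(\Kt/K,\Zp(1))$, so it is pseudo-null. The kernel of $X_{\Kt}\to X'_{\Kt}$ is a quotient of $\bigoplus_{v\mid p}\Zp\ps{\Gal(\Kt/K)/D_v}$, where $D_v$ is the decomposition group at $v$. Since $KF_\infty\subseteq\Kt$, each $D_v$ has rank at least two, and this kernel is pseudo-null as well. Together with \cite[Corollary 1.2.1]{LT}, this proves (b).

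Finally, for $i\geq2$ the module in (a) is isomorphic to $\varprojlim_LK_{2i-2}(\Op_L)[p^\infty]$ by \cite[Lemma 3.4]{Lim}. So (c) follows from (\ref{Lim}), which is \cite[Corollary 3.3]{Lim}.
\end{proof}

\section{Some further remarks}

We first show that the groups which capitulate in Theorem \ref{main} have large rank.

\begin{proposition}\label{large}
Fix $M\geq1$. For almost all $K$, the groups $A_K$ and $K_{2i-2}(\Op_K)[p^\infty]$, $i\geq2$, have $p$-rank at least $M$, and the $\La_K$-module $X_{\Kt}$ needs at least $M$ generators.
\end{proposition}

\begin{proof}
Let $K$ be cut out by $\chi$, and put $t=|Q(\chi)|$. For fixed $t_0$, the number of $\chi$ with $\N(\chi)\leq X$ and $t\leq t_0$ is $O(X(\log\log X)^{t_0}/\log X)=o(\cN(X))$.

By (\ref{gysin}), $H^1(G_{S\cup Q(\chi)},\Fp(i))$ has dimension at least $t-O(1)$. Restriction to $K$ has a kernel of dimension at most one, and its image is unramified outside $S$. By the Euler characteristic formula, $H^2(G_S(K),\Fp(i))$ has dimension at least $t-O(1)$. For $i\geq2$ this group is $K_{2i-2}(\Op_K)/p$. For $i=1$ its dimension differs from the $p$-rank of $A_K$ by $O(1)$. Lastly, $X_{\Kt}$ maps onto the kernel of the map from $A_K$ to the maximal unramified quotient of $\Gal(\Kt/K)$, and this quotient has rank at most $[K:\Q]$.
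\end{proof}

\begin{remark}
For $i\leq0$, Theorem \ref{main}(a) does not require the conjectures of Leopoldt and Schneider, which predict that $H^2(G_S(L),\Zp(i))$ is finite.
\end{remark}

\begin{remark}
The inequality $r\geq1$ is used to produce $F_\infty$, to produce $\psi$ in Proposition \ref{reduction}, and to obtain the inequality $n'<m+n$ in Lemma \ref{bertini}. The method therefore says nothing about totally real base fields. It also gives no rate of convergence, and it does not decide the conjecture for a field $K$ given in advance.
\end{remark}

\section{Some classes of examples}

Taking $F=\Q(\mu_p)$ for odd $p$, we obtain Greenberg's generalized conjecture for almost all Kummer extensions $\Q(\mu_p,\alpha^{1/p})$ with $\alpha\in\Q(\mu_p)$. This holds for every irregular prime, without assuming Vandiver's conjecture. By a theorem of Iwasawa \cite{Iw}, our hypotheses on $F$ pass to finite Galois $p$-extensions. So Theorem \ref{main} also applies over every finite Galois $p$-extension of an imaginary abelian field, and it may be applied repeatedly.

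We close with a family in which the base field varies. It makes up a positive proportion of all quartic fields, by \cite{Bh, CDO}.

\begin{corollary}\label{quartic}
Let $p=2$. Statements (a), (b) and (c) of Theorem \ref{main} hold for $100\%$ of the quartic fields that contain an imaginary quadratic field, ordered by absolute discriminant.
\end{corollary}

\begin{proof}
There are $\gg X$ such fields of discriminant at most $X$. By Theorem \ref{main}, those which contain a given imaginary quadratic field $F$ include $o(X)$ exceptions. It remains to bound the contribution of large $|d_F|$, which we do as in \cite{CDO}.

If $K=F(\sqrt\alpha)$, write $(\alpha)=\mathfrak a\mathfrak b^2$ with $\mathfrak a$ squarefree. Then $\N\mathfrak a\leq X/d_F^2$. By genus theory, each $\mathfrak a$ arises from $O(|d_F|^{1/4})$ fields $K$. The number of ideals of $F$ of norm at most $Y$ is $O(Y\log|d_F|)$, with an absolute implied constant. So the fields with $|d_F|>d$ number
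\[\ll X\sum_{n>d}n^{-7/4}\log n,\]
and the sum tends to $0$ as $d\to\infty$.
\end{proof}

\end{document}
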